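# A Dvoretzky–Kiefer–Wolfowitz Inequality for Multivariate Ranks and Quantiles: Optimal Uniform Rates

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the uniform rate of convergence of the empirical rank and quantile maps defined by semi-discrete optimal transport. Suppose that the reference distribution has a positive Lipschitz density on a convex body in $\mathbb R^d$ and that the population quantile map is bi-Lipschitz. Then the sup-norm error of the quantile map, up to the boundary, and that of the rank map, over all of $\mathbb R^d$, have exact order $(\log n/n)^{1/d}$ for $d\ge3$ and $n^{-1/2}\log n$ for $d=2$. The upper bound comes from an exponential tail inequality, and the rate is minimax optimal. Neither the target density nor the boundary needs to be smooth. We also show that the rate can fail if the reference density is only bounded away from zero and infinity.

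## 1. Introduction

Let $X_1,\dots,X_n$ be i.i.d. from a distribution $\nu$ on $\mathbb R^d$. For $d=1$, the Glivenko–Cantelli theorem says that the empirical distribution function converges uniformly, and the Dvoretzky–Kiefer–Wolfowitz inequality [5] says how fast. This paper proves the corresponding inequality for $d\ge2$, with ranks and quantiles defined by optimal transport (OT) as in [4, 7]; see also [15].

Fix a reference distribution $\mu$ on a compact convex set $\mathcal S$. The quantile map $Q=\nabla\psi$ is the gradient of a convex function that pushes $\mu$ to $\nu$. The rank map is $R=\nabla\psi^*$, where $\psi^*$ is the Legendre–Fenchel dual of $\psi$. Replacing $\nu$ by the empirical distribution gives $\hat Q_n$ and $\hat R_n$.

Ghosal and Sen [7, Theorem 4.1] proved a Glivenko–Cantelli theorem for these maps, which Segers [24] generalized. When $\psi$ and $\psi^*$ are strongly convex, they also bounded the uniform error on small interior balls [7, Theorem 5.4]. Their bound is $n^{-1/8}$ for $d=2$, $n^{-1/10}$ for $d=3$, and $n^{-2/(d(d+2))}$ for $d\geq4$ (with a logarithmic factor when $d=4$). They left its tightness open. We show that the correct rate is

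$$
\rho_{d,n}:=\begin{cases} n^{-1/2}\log n, & d=2,\\ (\log n/n)^{1/d}, & d\ge3.\end{cases}
$$

Our results are as follows.

**(I) A uniform tail bound.** Theorem 3.1 gives an exponential inequality for the uniform errors of $\hat Q_n$ and $\hat R_n$, and hence the rate $\rho_{d,n}$ in mean and almost surely.

**(a)** The bound is global. It holds up to the boundary of $\mathcal S$ for quantiles and on all of $\mathbb R^d$ for ranks. The set $\mathcal S$ may be any convex body, including the cube.

**(b)** We assume nothing about $\nu$ beyond the hypotheses of [7, Theorem 5.4]. The density of $\nu$ and the Hessian of $\psi$ may be discontinuous. We do require a Lipschitz density for $\mu$, which is chosen by the statistician and is usually uniform.

**(II) Optimality.** Theorem 3.2 shows that the errors are at least of order $\rho_{d,n}$ for *every* admissible $\nu$, and that no estimator has a better minimax rate.

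**(III) The role of the reference distribution.** Proposition 3.3 treats reference densities that are only bounded away from zero and infinity. The rate is then at least as fast as $n^{-1/(2d)}$ up to logarithms, which still improves on [7] in every dimension $d\ge2$. An example shows that the rate $\rho_{d,n}$ can fail in this generality for $d=2,3$.

The difficulty is that the linearized Monge–Ampère operator has merely measurable coefficients under our assumptions. Solutions $\theta$ of the linearized equation therefore need not have two derivatives. However, the vector field $(\nabla^2\psi)^{-1}\nabla\theta$ does have a square-integrable derivative, up to the boundary. This is enough to control both the sampling noise and the nonlinear remainder. We then work at one scale only, a large multiple of the maximal error itself.

Section 2 fixes notation and recalls three classical inequalities. Section 3 states the results and compares them with earlier work. The proofs are in Appendices A–C.

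## 2. Preliminaries

Throughout, $d\ge2$, $\mathcal S\subset\mathbb R^d$ is compact and convex with nonempty interior, and $\mu$ has a density $f$ on $\mathcal S$. After rescaling we may take $\operatorname{diam}\mathcal S=1$. We write $\|\cdot\|$ for the Euclidean or Frobenius norm, $|V|$ for Lebesgue measure, $\|\cdot\|_p$ for the norm of $L^p(\mathcal S)$, and $\|\cdot\|_{2,V}$ for that of $L^2(V)$.

By the Brenier–McCann theorem [21], there are convex functions $\psi$ and $\hat\psi_n$ whose gradients $Q$ and $\hat Q_n$ push $\mu$ to $\nu$ and to $n^{-1}\sum_i\delta_{X_i}$, respectively. Both functions are set to $+\infty$ outside $\mathcal S$, and $\hat\psi_n$ is piecewise affine on $\mathcal S$. The rank maps satisfy

$$
R(x)\in\operatorname*{arg\,max}_{u\in\mathcal S}\{\langle x,u\rangle-\psi(u)\},\qquad
\hat R_n(x)\in\operatorname*{arg\,max}_{u\in\mathcal S}\{\langle x,u\rangle-\hat\psi_n(u)\}.
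$$

Where a potential is not differentiable, any subgradient may be chosen. Define

$$
\Delta_n^Q:=\sup_{u\in\operatorname{Int}(\mathcal S)}\|\hat Q_n(u)-Q(u)\|,\qquad
\Delta_n^R:=\sup_{x\in\mathbb R^d}\|\hat R_n(x)-R(x)\|,\qquad
\Delta_n:=\max\{\Delta_n^Q,\Delta_n^R\}.
$$

We use the following assumptions, for a fixed $\lambda\in(0,1]$.

- **(A1)** $\lambda\le f\le\lambda^{-1}$ on $\mathcal S$.
- **(A2)** $f$ is $\lambda^{-1}$-Lipschitz on $\mathcal S$.
- **(A3)** $Q$ is Lipschitz on $\mathcal S$, and the eigenvalues of $H:=\nabla^2\psi$ lie in $[\lambda,\lambda^{-1}]$ a.e.

Under (A3), $R$ is single-valued and $\lambda^{-1}$-Lipschitz on $\mathbb R^d$, and $R\circ Q$ is the identity on $\mathcal S$. Unless stated otherwise, $c$ and $C$ are positive constants depending only on $d$, $\mathcal S$ and $\lambda$. For $t\in(0,1]$, put

$$L(t):=\log(e/t)\ \text{ if } d=2,\qquad L(t):=1\ \text{ if } d\ge3 .$$

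For $z\in\mathcal S$, let $\mathcal S_r(z):=\mathcal S\cap B_r(z)$, where $B_r(z)$ is the open ball. By convexity, $cr^d\le|\mathcal S_r(z)|\le Cr^d$ for $r\le1$. An *$r$-net* is a maximal subset of $\mathcal S$ whose points are at mutual distance at least $r$. The balls of radius $r$ about its points cover $\mathcal S$, and any fixed dilation of them has bounded overlap.

**Lemma 2.1 (Classical inequalities).**

(a) *(Poincaré.) If $V$ is a bounded convex domain and $\phi\in W^{1,2}(V)$ has mean zero, then $\|\phi\|_{2,V}\le C\operatorname{diam}(V)\|\nabla\phi\|_{2,V}$.*

(b) *(Sobolev.) For $r\le1$, $\|\phi\|_{2,\mathcal S_{4r}(z)}\le CrL(r)^{1/2}\|\phi\|_{W^{1,2}(\mathcal S)}$.*

(c) *(De Giorgi–Nash.) There is $\gamma=\gamma(d,\mathcal S,\lambda)\in(0,1)$ with the following property. Let $A$ be a measurable symmetric matrix field with eigenvalues in $[\lambda^2,\lambda^{-2}]$, and let $0<2r\le s\le1$. Suppose that $\phi\in W^{1,2}(\mathcal S)$ satisfies $\int\langle A\nabla\phi,\nabla\chi\rangle=0$ for all $\chi\in W^{1,2}(\mathcal S)$ vanishing outside $\mathcal S_s(z)$. Then*
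$$\operatorname{osc}_{\mathcal S_r(z)}\phi\le C(r/s)^\gamma s^{1-d/2}\|\nabla\phi\|_2 .$$

Part (b) is Hölder's inequality combined with $W^{1,2}\subset L^{2d/(d-2)}$ when $d\ge3$. When $d=2$, use instead $\|\phi\|_p\le C\sqrt p\,\|\phi\|_{W^{1,2}}$ with $p=2L(r)$. Part (c) is the interior estimate [9, Theorems 8.17 and 8.22], extended to the Lipschitz boundary by flattening and even reflection; see [22].

## 3. Uniform rate of convergence of the empirical quantile and rank maps

### 3.1. The upper bound

The following is our main result. It is proved in Appendix A.

**Theorem 3.1.** *Assume (A1)–(A3). For all $n\ge1$ and $t\in(0,1]$,*

$$
\mathbb P(\Delta_n>t)\le C\,t^{-d}\exp\Big(-\frac{c\,n\,t^d}{L(t)}\Big). \tag{3.1}
$$

*Consequently, $\mathbb E\Delta_n\le C\rho_{d,n}$ for $n\ge2$, and $\limsup_n\Delta_n/\rho_{d,n}\le C$ a.s.*

**Remark 3.1 (On assumption (A3)).** The strong convexity of $\psi$ and $\psi^*$ assumed in [7, Theorem 5.4] implies (A3). Unlike that theorem, we do not need the support of $\nu$ to be convex. Assumption (A3) holds, for example, if $\mu$ and $\nu$ have positive Hölder densities on smooth, uniformly convex bodies [3].

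**Remark 3.2 (Sample ranks).** The rank of $X_i$ may be any point of the cell $\{\hat Q_n=X_i\}$. Lemma A.1 below shows that $\Delta_n^R$ does not depend on this choice. Thus $\max_i\|\hat R_n(X_i)-R(X_i)\|=O(\rho_{d,n})$ a.s. for the randomized ranks of [7], and all $n$ cells have diameter $O(\rho_{d,n})$.

### 3.2. Lower bounds

The next theorem is proved in Appendix B.

**Theorem 3.2.** *Assume (A1)–(A3).*

(a) *As $n\to\infty$, $\mathbb P(\min\{\Delta_n^Q,\Delta_n^R\}\ge c\rho_{d,n})\to1$.*

(b) *Let $\mathcal P$ be the class of distributions satisfying (A3) with $\lambda/2$ in place of $\lambda$. For all large $n$ and every estimator $\tilde R_n$,*
$$
\sup_{\nu'\in\mathcal P}\mathbb P_{\nu'}\Big(\sup_x\|\tilde R_n(x)-R_{\nu'}(x)\|\ge c\rho_{d,n}\Big)\ge\frac13 .
$$
*The same holds for estimators of the quantile map.*

**Remark 3.3 (The planar case).** Let $\mu=\nu$ be uniform on the square. The transport that minimizes the *largest* displacement moves points by order $n^{-1/2}(\log n)^{3/4}$ [19]. By Theorems 3.1 and 3.2, the largest displacement of the quadratic OT map exceeds this by a factor of exact order $(\log n)^{1/4}$.

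### 3.3. The role of the reference distribution

It is natural to ask whether (A2) can be dropped. In general it cannot, as the following result shows. It is proved in Appendix C.

**Proposition 3.3.**

(a) *Under (A1) and (A3) alone, $\mathbb E\Delta_n\le Cn^{-1/(2d)}(\log n)^{3/2}$ for $n\ge2$.*

(b) *For every $d\ge2$ and $\beta>1/4$, there are $\mathcal S$ and a distribution $\mu$ satisfying (A1) for some $\lambda$ such that, for $\nu=\mu$, $\mathbb P(\min\{\Delta_n^Q,\Delta_n^R\}>n^{-\beta})\to1$.*

Thus Theorem 3.1 is false without (A2) for $d=2,3$, and the exponent in (a) is optimal for $d=2$.

**Remark 3.4 (What remains open).** We do not know the optimal exponent without (A2) when $d\ge3$. Our results also do not cover targets with unbounded support, for which [7, 24] give consistency.

### 3.4. Comparison with earlier work

The rate in [7] comes from interpolating an $L^2$ bound, which divides the exponent of the squared error by $d+2$. The sharp $L^2$ rates are now known [20]. Inserting them in that argument gives only $(\log n/n)^{1/4}$ for $d=2$ and $n^{-2/(d(d+2))}$ for $d\ge3$.

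More is known in the random matching problem, where $\mu=\nu$ is uniform. Ambrosio, Glaudo and Trevisan [1] showed that the planar displacement is uniformly small with high probability. The large-scale regularity theory of Goldman, Huesmann and Otto [11, 10] controls the displacement near a given point down to the microscopic scale. It iterates a harmonic approximation, and so uses the regularity of harmonic functions. Recently, Goldman, Koch and Trevisan [12] bounded all moments of the displacement by $n^{-1/d}(\log n)^{1+1/d}$, for bipartite matching on the torus with $d\ge3$ and power costs $p\ge2$. Theorem 3.1 concerns quadratic cost only, but it allows a general bi-Lipschitz map and a nonsmooth boundary, and its logarithmic factor is exact.

Our proofs borrow several ideas.

- Testing the push-forward relation against a solution of the linearized equation is the method of González-Sanz, Mordant and Sheng [13] and of Kono [18]. They study potentials and scalar functionals, assuming $\psi\in C^{3,\alpha}$ and a smooth boundary.
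- Lemma A.1(b) is a standard consequence of monotonicity; see [2, 7].
- Lemma A.2 localizes the stability argument of Gigli [8].
- Lemma A.3 rests on the Bochner–Reilly identity for convex domains; see [14, Section 3.1] and [17].
- Proposition 3.3(b) uses Kellogg's checkerboard solution [16].

## Appendix A. Proof of the results in Section 3.1

### A.1. Lemmas needed for Theorem 3.1

The points $U_i:=R(X_i)$ are i.i.d. from $\mu$; let $\hat\mu_n$ be their empirical distribution. Define

$$
T:=R\circ\hat Q_n,\qquad w:=\hat\psi_n-\psi,\qquad \tau(u):=\|T(u)-u\|,\qquad M:=\|\tau\|_\infty\le1 .
$$

Then $T$ pushes $\mu$ to $\hat\mu_n$. For a.e. $u$,

$$
\nabla w(u)=Q(T(u))-Q(u),\qquad \lambda\tau(u)\le\|\nabla w(u)\|\le\lambda^{-1}\tau(u). \tag{A.1}
$$

We measure the displacement and the oscillation of $w$ at scale $r$ by

$$
\mathcal E(r):=\sup_{z\in\mathcal S}r^{-d/2}\|\tau\|_{2,\mathcal S_r(z)},\qquad
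\Omega(r):=\sup_{z\in\mathcal S}\inf_{a\in\mathbb R}r^{-d/2}\|w-a\|_{2,\mathcal S_{5r}(z)} .
$$

Covering large balls by small ones gives

$$
\mathcal E(s)\le C\mathcal E(r),\qquad \mathcal E(r)\le(s/r)^{d/2}\mathcal E(s)\qquad(r\le s). \tag{A.2}
$$

The first lemma reduces the problem to bounding $M$.

**Lemma A.1.** *Assume (A1) and (A3).*

(a) *$\Delta_n^Q$ and $\Delta_n^R$ do not depend on the choice of subgradients, and both lie in $[cM,CM]$.*

(b) *There is $z\in\mathcal S$ with $\int_{\mathcal S_M(z)}\tau^2\ge cM^{d+2}$.*

For each $s\le1$, fix a partition of $\mathcal S$ into the Voronoi cells of an $s$-net. There are at most $Cs^{-d}$ cells $V$, and each has $\operatorname{diam}V\le2s$ and $\mu(V)\ge cs^d$. For $\varepsilon\in(0,1]$, let $\mathcal A(s,\varepsilon)$ be the event that $|\hat\mu_n(V)-\mu(V)|\le\varepsilon\mu(V)$ for all cells. By Chernoff's bound,

$$
\mathbb P(\mathcal A(s,\varepsilon)^c)\le Cs^{-d}\exp(-c\varepsilon^2ns^d). \tag{A.3}
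$$

The second lemma is a reverse Poincaré inequality.

**Lemma A.2.** *Assume (A1) and (A3). On $\mathcal A(s,\varepsilon)$, the following hold.*

(a) $\int_{\mathcal S}\tau^2\le C(\varepsilon+s^2)$.

(b) *If $M\le\ell\le1$ and $s\le\varepsilon\ell$, then $\mathcal E(\ell)\le C(\Omega(\ell)/\ell+\varepsilon\ell)$.*

Put $A:=fH^{-1}$. For $g\in L^2(\mathcal S)$ with mean zero, the Lax–Milgram theorem gives a unique $\theta\in W^{1,2}(\mathcal S)$ with mean zero such that

$$
\int_{\mathcal S}\langle A\nabla\theta,\nabla\phi\rangle=\int_{\mathcal S}g\phi\qquad\text{for all }\phi\in W^{1,2}(\mathcal S). \tag{A.4}
$$

The third lemma is the only place in the proof of Theorem 3.1 where (A2) enters directly.

**Lemma A.3.** *Assume (A1)–(A3). The field $\xi:=H^{-1}\nabla\theta$ belongs to $W^{1,2}(\mathcal S)$. For every $\chi\in C^\infty(\mathbb R^d)$,*
$$
\|\chi D\xi\|_2\le C\big(\|\chi g\|_2+\|(|\chi|+\|\nabla\chi\|)\,\xi\|_2\big).
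$$

The last lemma compares local contrasts of $w$ with centered sample means.

**Lemma A.4.** *Assume (A1)–(A3). Let $0<t\le r\le1$ and $z\in\mathcal S$. Let $g$ have mean zero, vanish outside $\mathcal S_{4r}(z)$, and satisfy $|g|\le r^{-d}$. There is a nonrandom Lipschitz function $\vartheta$ on $\mathcal S$ with*

$$
\|\vartheta\|_2+t^{d/2}\|\vartheta\|_\infty\le Cr^{2-d/2}L(r)^{1/2} \tag{A.5}
$$

*such that, whenever $M\le t$,*

$$
\Big|\int_{\mathcal S}gw-\int\vartheta\,d(\hat\mu_n-\mu)\Big|\le Ct\,\mathcal E(r). \tag{A.6}
$$

### A.2. Proof of Theorem 3.1

We choose constants $\delta\in(0,1)$, $K\ge1/\delta$ and $\varepsilon\in(0,1)$ below, in this order. For $t\le t_0:=1/K$, set $\ell:=Kt$ and $r:=\delta\ell$, so that $t\le r\le\ell\le1$.

**Step I: A good event.** Fix an $r$-net $\{y_i\}$, and call $i$ and $j$ neighbors if $\|y_i-y_j\|\le3r$. There are at most $Cr^{-d}$ neighboring pairs. For each of them, put

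$$
g_{ij}:=\frac{\mathbf 1_{\mathcal S_r(y_i)}}{|\mathcal S_r(y_i)|}-\frac{\mathbf 1_{\mathcal S_r(y_j)}}{|\mathcal S_r(y_j)|}.
$$

Lemma A.4 applies to a fixed multiple of $g_{ij}$. It therefore gives $\vartheta_{ij}$ satisfying (A.5) and (A.6) with $g=g_{ij}$. Define

$$
\mathcal G_t:=\mathcal A(\varepsilon t,\varepsilon)\cap\Big\{\Big|\int\vartheta_{ij}\,d(\hat\mu_n-\mu)\Big|\le\varepsilon r^2\text{ for all neighbors }i,j\Big\}.
$$

**Step II: On $\mathcal G_t$, it is impossible that $t/2<M\le t$.** Suppose that $\mathcal G_t$ occurs and $M\le t$. Let $w_i$ be the mean of $w$ on $\mathcal S_r(y_i)$. For neighbors $i,j$, (A.6) and (A.2) give

$$
|w_i-w_j|\le\varepsilon r^2+Ct\,\delta^{-d/2}\mathcal E(\ell).
$$

Fix $z\in\mathcal S$. The balls $\mathcal S_r(y_i)$ that meet $\mathcal S_{5\ell}(z)$ cover it, lie in $\mathcal S_{7\ell}(z)$, and have bounded overlap. By following a line segment, any two of their centers can be joined by a chain of at most $C\ell/r$ neighbors. Apply Poincaré's inequality on each ball and use (A.1) and (A.2). This gives

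$$
\Omega(\ell)\le Cr\,\mathcal E(\ell)+C\frac{\ell}{r}\big(\varepsilon r^2+t\,\delta^{-d/2}\mathcal E(\ell)\big).
$$

Insert this in Lemma A.2(b). For some $C_1\ge1$ independent of $\delta,K,\varepsilon$, we obtain

$$
\mathcal E(\ell)\le C_1\big(\delta+\delta^{-1-d/2}K^{-1}\big)\mathcal E(\ell)+C_1\varepsilon Kt .
$$

Take $\delta:=1/(4C_1)$ and $K:=4C_1\delta^{-1-d/2}$. Then $\mathcal E(\ell)\le2C_1\varepsilon Kt$.

If also $M>t/2$, Lemma A.1(b) gives $\mathcal E(\ell)\ge c_1K^{-d/2}t$. These two bounds contradict each other once $\varepsilon<c_1K^{-1-d/2}/(2C_1)$. Fix such an $\varepsilon$.

**Step III: The probability of the good event.** Now $r$ is a fixed multiple of $t$. By (A.5),

$$\operatorname{Var}_\mu(\vartheta_{ij})\le Ct^{4-d}L(t),\qquad\|\vartheta_{ij}\|_\infty\le Ct^{2-d}L(t).$$

Bernstein's inequality yields

$$
\mathbb P\Big(\Big|\int\vartheta_{ij}\,d(\hat\mu_n-\mu)\Big|>\varepsilon r^2\Big)\le2\exp\big(-cnt^d/L(t)\big).
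$$

A union bound, (A.3) and Step II now give

$$
\mathbb P(t/2<M\le t)\le Ct^{-d}\exp\big(-cnt^d/L(t)\big)\qquad(t\le t_0). \tag{A.7}
$$

**Step IV: Summation over scales.** On $\mathcal A(\varepsilon_0,\varepsilon_0)$, Lemmas A.1(b) and A.2(a) give $M^{d+2}\le C\varepsilon_0$. Taking $\varepsilon_0$ to be a small constant, we get $\mathbb P(M>t_0/2)\le Ce^{-cn}$.

If $t<M\le t_0/2$, then $2^{k-1}t<M\le2^kt\le t_0$ for some $k\ge1$. Sum (A.7) over these $k$, using that $t^d/L(t)$ is increasing. This proves (3.1) with $M$ in place of $\Delta_n$, and Lemma A.1(a) transfers it to $\Delta_n$.

For a large enough constant $C$, (3.1) gives $\mathbb P(\Delta_n>C\rho_{d,n})\le Cn^{-2}$. Since $\Delta_n$ is bounded, the remaining claims follow from this and the Borel–Cantelli lemma. ∎

### A.3. Proof of Lemma A.1

(a) At an interior point of its domain, the subdifferential of a convex function is the convex hull of limits of nearby gradients [23, Theorem 25.6]. Since $Q$ and $R$ are continuous, each of $\Delta_n^Q$ and $\Delta_n^R$ equals the supremum of the error over *all* subgradients. In particular, $\Delta_n^Q=\|\nabla w\|_\infty\in[\lambda M,M/\lambda]$.

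For a.e. $u$ we have $u\in\partial\hat\psi_n^*(\hat Q_n(u))$ and $R(\hat Q_n(u))=T(u)$. Hence $\Delta_n^R\ge M$.

Finally, let $u=R(x)$ and $\hat u=\hat R_n(x)$. Strong convexity of $\psi$ and the maximality of $\hat u$ give

$$
\tfrac\lambda2\|u-\hat u\|^2\le\langle x,u-\hat u\rangle-\psi(u)+\psi(\hat u)\le w(u)-w(\hat u)\le\Delta_n^Q\|u-\hat u\| .
$$

So $\Delta_n^R\le2\Delta_n^Q/\lambda$.

(b) Choose a differentiability point $u$ of $\hat\psi_n$ with $m:=\tau(u)\in[M/2,M]$. Put $z:=(u+T(u))/2\in\mathcal S$. By (A3),
$$\langle Q(T(u))-Q(z),z-u\rangle\ge\lambda m^2/4 .$$
Since $Q$ is Lipschitz, there is a small constant $c_0$ such that
$$\langle Q(T(u))-Q(u'),u'-u\rangle\ge\lambda m^2/8\qquad\text{for }u'\in\mathcal S_{c_0m}(z).$$
Monotonicity of $\hat Q_n$ gives $\langle Q(T(u'))-Q(T(u)),u'-u\rangle\ge0$ for a.e. $u'$. Adding the two inequalities and using $\|u'-u\|\le m$, we get $\|\nabla w\|\ge\lambda m/8$ a.e. on $\mathcal S_{c_0m}(z)$. The claim follows from (A.1). ∎

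### A.4. Proof of Lemma A.2

For $u,y\in\mathcal S$, define

$$
\mathcal D(u,y):=\psi(u)-\psi(y)-\langle Q(y),u-y\rangle,\qquad v(y):=\min_{u\in\mathcal S}\{w(u)+\mathcal D(u,y)\}.
$$

By (A3), $\frac\lambda2\|u-y\|^2\le\mathcal D(u,y)\le\frac1{2\lambda}\|u-y\|^2$. For a.e. $u$ we have $\nabla\hat\psi_n(u)=Q(T(u))$, so $u$ attains the minimum that defines $v(T(u))$. Thus

$$
v(T(u))=w(u)+\mathcal D(u,T(u))\ge w(u)+\tfrac\lambda2\tau(u)^2,\qquad v(y)\le w(u)+\tfrac1{2\lambda}\|u-y\|^2 . \tag{A.8}
$$

These relations remain true if a constant is subtracted from both $w$ and $v$.

We prove (b) first. Fix $z$, and normalize $w$ to have mean zero on $W:=\mathcal S_{5\ell}(z)$. Let $\zeta:\mathcal S\to[0,1]$ be $\ell^{-1}$-Lipschitz, equal to $1$ on $\mathcal S_{2\ell}(z)$ and to $0$ outside $\mathcal S_{3\ell}(z)$.

Every cell $V$ that meets $\mathcal S_{3\ell}(z)$ lies in $W$. For $u,y$ in such a cell, (A.8) gives

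$$
\zeta(y)v(y)\le\zeta(u)w(u)+2\varepsilon|w(u)|+Cs^2 .
$$

Average in $u$ with respect to $\mu|_V/\mu(V)$, integrate in $y$ with respect to $\hat\mu_n|_V$, and sum over these cells. Since $|\hat\mu_n(V)/\mu(V)-1|\le\varepsilon$,

$$
\int\zeta v\,d\hat\mu_n\le\int\zeta w\,d\mu+C\int_W(\varepsilon|w|+s^2).
$$

On the other hand, $T$ pushes $\mu$ to $\hat\mu_n$ and $\tau\le\ell$. So (A.8) also gives

$$
\int\zeta v\,d\hat\mu_n\ge\int(\zeta\circ T)\big(w+\tfrac\lambda2\tau^2\big)\,d\mu\ge\int\zeta w\,d\mu-\frac C\ell\int_W|w|\tau+c\int_{\mathcal S_\ell(z)}\tau^2 .
$$

Combine the two displays, apply the Cauchy–Schwarz inequality and (A.2), and take the supremum over $z$. We obtain

$$
\mathcal E(\ell)^2\le C\,\frac{\Omega(\ell)}\ell\big(\mathcal E(\ell)+\varepsilon\ell\big)+C\varepsilon^2\ell^2,
$$

which implies (b).

For (a), repeat the argument with $\zeta\equiv1$ and $W=\mathcal S$. The term involving $|w|\tau$ is then absent, and $|w|\le\lambda^{-1}$ by (A.1). ∎

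### A.5. Proof of Lemma A.3

**The smooth case.** Suppose that $\partial\mathcal S$, $\psi$, $f$ and $g$ are smooth. Then $\theta$ is smooth up to the boundary, $\operatorname{div}(f\xi)=-g$, and $\xi$ is tangent to $\partial\mathcal S$.

Differentiating $\nabla\theta=H\xi$ gives
$$(HD\xi)_{ij}=\partial_{ij}\theta-\sum_k\xi_k\,\partial_{ijk}\psi ,$$
so $HD\xi$ is symmetric. Hence $H^{1/2}D\xi\,H^{-1/2}$ is symmetric too, and

$$
\operatorname{tr}\big((D\xi)^2\big)=\|H^{1/2}D\xi\,H^{-1/2}\|^2\ge\lambda^2\|D\xi\|^2 . \tag{A.9}
$$

No bound on the third derivatives of $\psi$ is involved.

Let $Z:=\chi\xi$. We have the identity

$$(\operatorname{div}Z)^2-\operatorname{tr}\big((DZ)^2\big)=\operatorname{div}\big(Z\operatorname{div}Z-(DZ)Z\big).$$

Let $\mathbf n$ be the outer normal. Since $Z$ is tangent to the boundary,

$$
\int_{\mathcal S}\Big[(\operatorname{div}Z)^2-\operatorname{tr}\big((DZ)^2\big)\Big]=\int_{\partial\mathcal S}\langle(D\mathbf n)Z,Z\rangle\ge0,
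$$

where the sign comes from the convexity of $\mathcal S$. Moreover, by (A.9) and the equation,

$$
\operatorname{tr}\big((DZ)^2\big)\ge\lambda^2\chi^2\|D\xi\|^2-2|\chi|\,\|D\xi\|\,\|\xi\|\,\|\nabla\chi\|,
$$
$$
\operatorname{div}Z=\langle\xi,\nabla\chi\rangle-\frac{\chi}{f}\big(g+\langle\xi,\nabla f\rangle\big).
$$

Young's inequality and (A1)–(A2) give the estimate, with $C$ depending only on $\lambda$.

**The general case.** By density and linearity, we may assume that $g\in C_c^\infty(\operatorname{Int}(\mathcal S))$. Exhaust $\operatorname{Int}(\mathcal S)$ by an increasing sequence of smooth convex bodies $\mathcal S^k$ that contain the support of $g$. Let $\psi_k$ and $f_k$ be mollifications of $\psi$ and $f$ at a scale smaller than $\operatorname{dist}(\mathcal S^k,\partial\mathcal S)$ and tending to zero. They obey the bounds in (A1)–(A3) on $\mathcal S^k$. The corresponding matrices $H_k$ and $A_k$ converge boundedly a.e. to $H$ and $A$.

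Let $\theta_k$ solve (A.4) on $\mathcal S^k$ with coefficient $A_k$. By Lemma 2.1(a), the fields $\mathbf 1_{\mathcal S^k}\nabla\theta_k$ are bounded in $L^2(\mathcal S)$. Any weak limit point is the gradient of a solution of (A.4), and hence equals $\nabla\theta$. The energies also converge:

$$
\int_{\mathcal S^k}\langle A_k\nabla\theta_k,\nabla\theta_k\rangle=\int g\theta_k\to\int g\theta=\int_{\mathcal S}\langle A\nabla\theta,\nabla\theta\rangle .
$$

So the convergence is strong, and $\mathbf 1_{\mathcal S^k}H_k^{-1}\nabla\theta_k\to\xi$ in $L^2$. The estimate passes to the limit by weak lower semicontinuity. Taking $\chi\equiv1$ shows that $\xi\in W^{1,2}(\mathcal S)$. ∎

### A.6. Proof of Lemma A.4

Let $\theta$ solve (A.4), and put $\xi:=H^{-1}\nabla\theta$. We construct $\vartheta$ by smoothing $\theta$ at scale $t$.

**Step I: The size of $\theta$.** Since $g$ has mean zero, Poincaré's inequality gives

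$$
\Big|\int g\phi\Big|\le Cr^{1-d/2}\|\nabla\phi\|_{2,\mathcal S_{4r}(z)}\qquad\text{for }\phi\in W^{1,2}(\mathcal S). \tag{A.10}
$$

Taking $\phi=\theta$ yields $\|\xi\|_2\le Cr^{1-d/2}$.

Next let $\phi$ solve (A.4) with right-hand side $\theta$, so that $\|\theta\|_2^2=\int g\phi$. The energy estimate and Lemma A.3 give $\|H^{-1}\nabla\phi\|_{W^{1,2}}\le C\|\theta\|_2$. Apply (A.10), and then apply Lemma 2.1(b) to $H^{-1}\nabla\phi$. We obtain

$$
\|\theta\|_2+r\|\xi\|_2\le Cr^{2-d/2}L(r)^{1/2}. \tag{A.11}
$$

**Step II: The decay of $D\xi$.** Let $8r\le s\le1$ and $F:=\mathbf 1_{\mathcal S\setminus\mathcal S_s(z)}\nabla\theta$. Choose $\phi$ such that
$$\int\langle A\nabla\phi,\nabla\chi\rangle=\int\langle F,\nabla\chi\rangle\qquad\text{for all }\chi\in W^{1,2}(\mathcal S).$$
Then $\|\nabla\phi\|_2\le C\|F\|_2$, and Lemma 2.1(c) applies to $\phi$. Hence

$$
\|F\|_2^2=\int g\phi\le C\operatorname{osc}_{\mathcal S_{4r}(z)}\phi\le C(r/s)^\gamma s^{1-d/2}\|F\|_2 .
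$$

Use Lemma A.3 with a cutoff that vanishes on $B_s(z)$ and equals $1$ outside $B_{2s}(z)$, and again with $\chi\equiv1$. This gives

$$
\|D\xi\|_{2,\mathcal S\setminus\mathcal S_{2s}(z)}\le C(r/s)^\gamma s^{-d/2},\qquad\|D\xi\|_2\le Cr^{-d/2}.
$$

Put $m(u):=(1+\|u-z\|/r)^{d+\gamma}$. Summing over dyadic annuli, and using (A.2) for the second bound, we get

$$
\int m\,\|D\xi\|^2\le Cr^{-d},\qquad\int\frac{\tau^2}m\le Cr^d\mathcal E(r)^2 . \tag{A.12}
$$

**Step III: Smoothing.** For a set $V=\mathcal S_s(y)$, let $p_V$ be the mean of $\xi$ on $V$. Define $P_V:=a_V+\langle p_V,Q\rangle$, choosing the constant $a_V$ so that $P_V$ and $\theta$ have the same mean on $V$. Since $\nabla(\theta-P_V)=H(\xi-p_V)$, two applications of Poincaré's inequality give

$$
\|\xi-p_V\|_{2,V}+s^{-1}\|\theta-P_V\|_{2,V}\le Cs\|D\xi\|_{2,V}. \tag{A.13}
$$

Fix a $t$-net $\{z_j\}$. Let $\{\chi_j\}$ be a partition of unity on $\mathcal S$ such that $\chi_j$ is $C/t$-Lipschitz and vanishes outside $V_j:=\mathcal S_{2t}(z_j)$. Define

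$$
\vartheta:=\sum_j\chi_jP_{V_j}.
$$

On $V_j$ we have $|P_{V_j}|\le Ct^{-d/2}(\|\theta\|_{2,V_j}+t\|\xi\|_{2,V_j})$. Together with (A.11) and the bounded overlap of the $V_j$, this proves (A.5).

**Step IV: The remainder.** Fix $k$, and put $W_k:=\mathcal S_{6t}(z_k)$ and $b_k:=t^{1-d/2}\|D\xi\|_{2,W_k}$. If $V_j$ meets $V_k$, then $V_j\subset W_k$. Averaging $\xi-p_{W_k}$ and $\theta-P_{W_k}$ over $V_j$ and using (A.13), we find

$$
\|p_{V_j}-p_{W_k}\|\le Cb_k,\qquad\sup_{W_k}|P_{V_j}-P_{W_k}|\le Ctb_k .
$$

Therefore $\vartheta-P_{W_k}=\sum_j\chi_j(P_{V_j}-P_{W_k})$ is $Cb_k$-Lipschitz on $V_k$.

Suppose that $M\le t$. For a.e. $u\in\mathcal S_t(z_k)$ we have $T(u)\in V_k$. By (A.1), we also have the exact identity

$$P_{W_k}(T(u))-P_{W_k}(u)=\langle p_{W_k},\nabla w(u)\rangle .$$

It follows that

$$
\big|\vartheta(T(u))-\vartheta(u)-\langle\xi(u),\nabla w(u)\rangle\big|\le C\big(b_k+\|\xi(u)-p_{W_k}\|\big)\tau(u).
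$$

By (A.13), the integral of the right-hand side over $\mathcal S_t(z_k)$ is at most $Ct\|D\xi\|_{2,W_k}\|\tau\|_{2,W_k}$.

The sets $W_k$ have bounded overlap. Since $t\le r$, the weight $m$ varies by a bounded factor on each of them. Summing over $k$ and using the Cauchy–Schwarz inequality and (A.12), we obtain

$$
\int\big|\vartheta\circ T-\vartheta-\langle\xi,\nabla w\rangle\big|\,d\mu\le Ct\Big(\int m\|D\xi\|^2\Big)^{1/2}\Big(\int\frac{\tau^2}m\Big)^{1/2}\le Ct\,\mathcal E(r).
$$

Finally, $\int(\vartheta\circ T-\vartheta)\,d\mu=\int\vartheta\,d(\hat\mu_n-\mu)$, while (A.4) gives $\int\langle\xi,\nabla w\rangle\,d\mu=\int gw$. This proves (A.6). ∎

## Appendix B. Proof of Theorem 3.2

Throughout, $n$ is large and $\kappa>0$ is a small constant.

### B.1. A family of alternatives

Choose a ball $B_{c_0}(u_0)\subset\mathcal S$, and put $B:=B_{\lambda c_0/2}(Q(u_0))$. Then $R(B)\subset B_{c_0/2}(u_0)$, and $Q\circ R$ is the identity on $B$.

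Fix $\Xi\in C_c^\infty(B_1(0))$ with $\Xi(x)=\langle e_1,x\rangle$ for $\|x\|\le1/2$, where $e_1$ is the first coordinate vector. Define

$$
\varphi(x):=a\sum_{k=0}^{m-1}2^{-k}b\;\Xi(2^kx/b),
$$

where

$$
(a,b,m):=\begin{cases}(\kappa n^{-1/2},\ n^{-1/8},\ \lfloor\frac18\log_2n\rfloor),&d=2,\\(\kappa\rho_{d,n},\ \rho_{d,n},\ 1),&d\ge3.\end{cases}
$$

Then $am\asymp\kappa\rho_{d,n}$, and $\nabla\varphi=am\,e_1$ on $B_{2^{-m}b}(0)$. The Hessians of the summands are supported on disjoint annuli. Using Poincaré's inequality for the gradient term, we get

$$
\|\nabla^2\varphi\|\le C\kappa,\qquad\int\big(\|\nabla\varphi\|^2+\|\nabla^2\varphi\|^2\big)\le Ca^2\sum_{k<m}(2^{-k}b)^{d-2}\le C\kappa^2\frac{\log n}n .
$$

Choose $N\ge n^{1/5}$ disjoint balls $B_b(x_j)\subset B$. On $Q(\mathcal S)$, put $R_j:=R+\nabla\varphi(\cdot-x_j)$.

The map $R_j\circ Q$ differs from the identity by a $C\kappa$-Lipschitz map with compact support in $\operatorname{Int}(\mathcal S)$. It is therefore a bi-Lipschitz bijection of $\mathcal S$, and $Q_j:=R_j^{-1}$ is well defined and Lipschitz. Its Jacobian is symmetric, with eigenvalues in $[\lambda/2,2/\lambda]$ a.e. Hence $Q_j=\nabla\psi_j$ is the quantile map of a distribution $\nu_j\in\mathcal P$, whose rank map equals $R_j$ on $Q(\mathcal S)$.

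The density of $\nu_j$ is $f(R_j)\det DR_j$. By (A1)–(A3), we can write $d\nu_j=(1+h_j)\,d\nu$, where $h_j$ is supported in $B_b(x_j)$ and $\int h_j^2\,d\nu\le C\kappa^2(\log n)/n$.

Let $\mathbb P_j:=\nu_j^{\otimes n}$, $\mathbb P:=\nu^{\otimes n}$ and $\bar{\mathbb P}:=N^{-1}\sum_j\mathbb P_j$. The $h_j$ have mean zero and disjoint supports, so for small $\kappa$,

$$
\chi^2(\bar{\mathbb P},\mathbb P)=\frac1{N^2}\sum_j\Big[\Big(1+\int h_j^2\,d\nu\Big)^n-1\Big]\le\frac{n^{C\kappa^2}}N\to0 . \tag{B.1}
$$

In particular, the total variation distance between $\bar{\mathbb P}$ and $\mathbb P$ tends to zero.

### B.2. Proof of part (b)

We have $\|R_j(x_j)-R(x_j)\|=am$. Let $\mathcal B$ be the event that $\sup_x\|\tilde R_n(x)-R(x)\|<am/2$.

If $\mathbb P(\mathcal B)\le1/2$, then $\nu$ itself gives the lower bound. Otherwise (B.1) shows that $\mathbb P_j(\mathcal B)\ge1/3$ for some $j$. On $\mathcal B$, the error in estimating $R_j$ exceeds $am/2$.

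The same argument applies to quantiles, because $\|Q_j-Q\|\ge\lambda am$ at the point $R_j(x_j)$. ∎

### B.3. Proof of part (a)

By Lemma A.1(a), it suffices to bound either $M$ or $\Delta_n^Q$ from below.

**The case $d\ge3$.** Put $s:=\kappa\rho_{d,n}$, and choose at least $cs^{-d}$ disjoint sets $\mathcal S_s(z_j)$. For small $\kappa$, each of them contains no $U_i$ with probability at least $(1-Cs^d)^n\ge n^{-1/2}$. These events are pairwise negatively correlated, and the expected number that occur tends to infinity. By Chebyshev's inequality, at least one occurs with probability tending to one. In that case $M\ge s/2$.

**The case $d=2$.** Put $u_j:=R(x_j)$ and $r:=\lambda n^{-1/4}/4$. Note that $am=o(r)$ and $2^{-m}b\ge n^{-1/4}$. For $u\in B_{2r}(u_j)$ we therefore have $Q_j(u)=Q(u-am\,e_1)$. By (A3), $\partial_1(\psi-\psi_j)\ge\lambda am$ on this ball. Setting

$$
g:=\frac{\mathbf 1_{B_r(u_j+re_1)}-\mathbf 1_{B_r(u_j)}}{|B_r(0)|},
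$$

we obtain $\int g(\psi-\psi_j)\ge\lambda amr$.

Apply Theorem 3.1 and Lemma A.4 to the model $\nu_j$, with $t=C\rho_{2,n}$. The constants do not depend on $j$. With $\mathbb P_j$-probability $1-O(n^{-2})$,

$$
\Big|\int g(\hat\psi_n-\psi_j)\Big|\le|Z_j|+C\rho_{2,n}^2,
$$

where $Z_j$ is a centered sample mean with variance at most $Cr^2(\log n)/n$.

Now $amr\asymp r(\log n)/\sqrt n$ and $\rho_{2,n}^2=o(amr)$. By Chebyshev's inequality, uniformly in $j$,

$$\mathbb P_j\Big(\Big|\int g(\hat\psi_n-\psi)\Big|\ge\lambda amr/2\Big)\to1 .$$

But $|\int g(\hat\psi_n-\psi)|\le r\sup\|\hat Q_n-Q\|$. Hence the event $\{\sup\|\hat Q_n-Q\|\ge\lambda am/2\}$, which does not involve $j$, has $\bar{\mathbb P}$-probability tending to one. By (B.1), its $\mathbb P$-probability also tends to one. ∎

## Appendix C. Proof of Proposition 3.3

### C.1. Proof of part (a)

We use the following consequence of [6, Theorem 1.1]. Under (A1), outside an event of probability $O(n^{-2})$, there is a coupling of $\mu$ and $\hat\mu_n$ that moves no point by more than $\eta:=Cn^{-1/d}(\log n)^{3/4}$. Work on the event that this coupling exists, with $n$ large.

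Write $\mathcal D_T(u):=\mathcal D(u,T(u))$. By (A.8), every increasing function $\Phi$ satisfies

$$
\int\Phi(w+\mathcal D_T)\,d\mu=\int\Phi(v)\,d\hat\mu_n\le\int\Phi\Big(w+\frac{\eta^2}{2\lambda}\Big)\,d\mu . \tag{C.1}
$$

Let $\omega:=\operatorname{osc}_{\mathcal S}w$. Since $v\le w$, (A.8) also gives $\frac\lambda2\tau^2\le\mathcal D_T\le\omega$. By Lemma A.1(a), it suffices to prove that $\omega\le\eta(\log n)^2$. Suppose that this fails.

Normalize $w$ to have $\mu$-median zero. Put $k:=8\log n$ and $a:=\pm k/\omega$, choosing the sign so that $\max(aw)\ge k/2$. Take $\Phi(s)=e^{as}/a$ in (C.1). Since $|a|\mathcal D_T\le k$ and $|a|\eta^2/(2\lambda)\le1$,

$$
\frac1{1+k}\int e^{aw}\mathcal D_T\,d\mu\le\frac{\eta^2}\lambda\int e^{aw}\,d\mu .
$$

The function $h:=e^{aw/2}$ has median $1$. Poincaré's inequality, (A.1) and the last display give

$$
\int(h-1)^2\,d\mu\le C\int\|\nabla h\|^2\,d\mu\le Ck^3\frac{\eta^2}{\omega^2}\int h^2\,d\mu\le\frac14\int h^2\,d\mu .
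$$

Hence $\int h^2\,d\mu\le4$.

On the other hand, $w$ is $\lambda^{-1}$-Lipschitz, so $aw\ge k/4$ on a set of measure at least $c\omega^d\ge c/n$. This gives $\int h^2\,d\mu\ge cn$, a contradiction. ∎

### C.2. Proof of part (b)

Choose $\sigma\in(0,1)$ with $\beta(2-\sigma)>1/2$, and put $r:=n^{-\beta}$. Constants in this proof may depend on $\sigma$.

Let $\mathcal S$ be the product of the closed unit disc and $[0,1]^{d-2}$; we do not normalize its diameter. Use polar coordinates $(\varrho,\alpha)$ in the first two variables. Let $f$ be proportional to $1$ on $\{|u_2|<|u_1|\}$ and to $\tan^2(\sigma\pi/4)$ elsewhere. Take $\nu=\mu$, so that $Q$ is the identity and $\nabla w(u)=T(u)-u$.

Define

$$
\Theta(\alpha):=\begin{cases}\cos(\sigma\alpha)/\cos(\sigma\pi/4),&|\alpha|\le\pi/4,\\ \sin(\sigma(\pi/2-\alpha))/\sin(\sigma\pi/4),&\pi/4\le\alpha\le3\pi/4,\end{cases}
$$

and extend it by $\Theta(\alpha+\pi)=-\Theta(\alpha)$. Both $\Theta$ and $f\Theta'$ are continuous, and $(f\Theta')'=-\sigma^2f\Theta$. Therefore

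$$G_0:=(\varrho^\sigma+\varrho^{-\sigma})\Theta(\alpha)$$

solves $\operatorname{div}(f\nabla G_0)=0$ on $\{\varrho>0\}$, with zero normal derivative on $\partial\mathcal S$.

Let $G:=\chi(\varrho/r)G_0$, where $\chi$ is smooth, vanishes on $[0,1]$ and equals $1$ on $[2,\infty)$. Then $g:=-\operatorname{div}(f\nabla G)$ is supported in $\{\varrho\le2r\}$, is bounded by $Cr^{-2-\sigma}$, and is odd in $(u_1,u_2)$.

Suppose that $M\le r$. Then $w$ is $r$-Lipschitz, so

$$
\Big|\int\langle\nabla G,\nabla w\rangle\,d\mu\Big|=\Big|\int gw\Big|\le Cr^{2-\sigma}.
$$

Consider the Taylor remainder $|G(T(u))-G(u)-\langle\nabla G(u),T(u)-u\rangle|$. At distance more than $r$ from the hyperplanes $\{u_1=\pm u_2\}$, it is at most $Cr^2(r+\varrho)^{-2-\sigma}$. At all other points it is at most $Cr(r+\varrho)^{-1-\sigma}$. Each bound integrates to $O(r^{2-\sigma})$ over its region. Thus $M\le r$ implies

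$$
\sqrt n\,\Big|\int G\,d(\hat\mu_n-\mu)\Big|\le C\sqrt n\,r^{2-\sigma}\to0 .
$$

However, $G\to G_0$ in $L^2(\mu)$ as $n\to\infty$. So $\sqrt n\int G\,d(\hat\mu_n-\mu)$ has a nondegenerate normal limit, and it follows that $\mathbb P(M\le r)\to0$. Since here $\Delta_n^Q=M\le\Delta_n^R$, the proof is complete. ∎
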